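\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\co}{\colon\thinspace}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Cycles of bounded density]{On realizing homology classes by cycles of bounded density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that cycles of bounded density do not suffice to realize the mod $2$ homology classes of any fixed codimension greater than one. Consequently, given any bound, there is a class of that codimension whose area-minimizing representatives all exceed the bound at some point, whatever the Riemannian metric. The same holds for integral classes in codimension greater than two. The obstructions come from a structure theorem: a class realized with bounded density is a characteristic class, taken from a fixed finite list, on each member of an open cover of bounded size. In codimension two, the density required in manifolds of dimension $n$ lies between constant multiples of $\sqrt{\log n}$ and $\log n$.
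\end{abstract}

\maketitle

\section{Introduction}

Let $Z$ be a mod $2$ cycle of dimension $m=n-k$ in a closed Riemannian manifold $N^n$, where $0<k<n$. Cycles are only required to be rectifiable and of finite area. Thus $Z$ could be a subcomplex of a smooth triangulation, or come from a smooth map of closed manifolds, or be the reduction of an integral current. We say that $Z$ {\em realizes} the class $x\in H^k(N;\Z_2)$ which is Poincar\'e dual to its homology class. It is known that $Z$ cannot always be chosen nonsingular. Can the severity of its singularities at least be bounded in terms of the codimension? If $Z$ is to be area-minimizing, can its densities be kept bounded by a good choice of metric?

We measure severity by a single number. For a measure $\mu$ on $N$ put
\[
F_r(\mu,p)=(2\pi r^2)^{-m/2}\int_N e^{-d(p,q)^2/2r^2}\,d\mu(q),\qquad
\Theta(\mu)=\limsup_{r\to0}\ \sup_{p\in N}F_r(\mu,p).
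\]
The {\em density} of $Z$ is $\Theta(Z)=\Theta(\mu_Z)$, where $\mu_Z$ is its area measure. This is a small-scale version of the entropy of Colding and Minicozzi \cite{CM}. It equals $1$ for a submanifold, and counts the largest number of sheets through a point for a self-transverse immersion. We write $\Theta(x)$ for the infimum of $\Theta(Z)$ over {\em all metrics} on $N$ and all cycles $Z$ realizing $x$.

\begin{thm}\label{main}
Given $k>1$ and $D>0$, there is a closed manifold $N$ and a class $x\in H^k(N;\Z_2)$ with $\Theta(x)>D$. For suitable $s$ and $a$ one may take
\[
N=(\RP^a)^{ks},\qquad x=\sum_{i=1}^s t_{i1}t_{i2}\cdots t_{ik},
\]
where the $t_{il}$ are the generators of degree one. If $k>2$, there are also examples in which $N$ is orientable and $x$ is the reduction of an integral class. If $k>2$ is even, $N$ may be a product of complex projective spaces.
\end{thm}

Call a cycle {\em locally algebraic of degree at most $D$} if each point of $N$ has a $C^1$ chart in which the cycle is contained in the real points of a complex affine variety of pure dimension $m$ and degree at most $D$.

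\begin{cor}\label{applications}
Let $x\in H^k(N;\Z_2)$ satisfy $\Theta(x)>D$.
\begin{enumerate}
\item[(a)] For every metric on $N$, every area-minimizing mod $2$ cycle realizing $x$ has a point at which its density, in the usual sense, exceeds $D$. So does every area-minimizing integral cycle whose reduction realizes $x$. More generally, so does every stationary $m$-varifold whose weight is at least $\mu_Z$ for some cycle $Z$ realizing $x$.
\item[(b)] No cycle which is locally algebraic of degree at most $D$ realizes $x$.
\item[(c)] If $N$ is a complex projective manifold and an algebraic cycle $\sum n_iZ_i$ realizes $x$ mod $2$, then $\bigcup Z_i$ has a point of multiplicity greater than $D$.
\end{enumerate}
\end{cor}

Theorem \ref{main} is deduced from the following description of the classes of bounded density. Its point is that the list of groups depends neither on $N$ nor on the dimension of $N$.

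\begin{thm}\label{structure}
Given $k$ and $D$, there are compact Lie groups $G_1,\ldots,G_l$ and classes $y_i\in H^k(BG_i;\Z_2)$ with the following property. If $x\in H^k(N;\Z_2)$ and $\Theta(x)\le D$, then $N$ is covered by open sets $U_1,\ldots,U_l$ such that $x|_{U_i}$ is the pullback of $y_i$ under some map $U_i\to BG_i$.
\end{thm}

Let $\Theta(n,k)$ be the supremum of $\Theta(x)$ over all classes of degree $k$ in closed $n$-manifolds. Then $\Theta(n,1)=1$, whereas $\Theta(n,k)$ is unbounded in $n$ for $k>1$. The growth is slow.

\begin{thm}\label{growth}
There are constants $C_k$ and $c_0>0$ such that $\Theta(n,k)\le C_k(\log n)^{k/2}$ for all $n>k$, and $\Theta(n,2)\ge c_0\sqrt{\log n}$ for all large $n$.
\end{thm}

We have not been able to close the gap in codimension two, and for $k>2$ our argument gives no useful lower rate of growth.

The subject goes back to Thom \cite{Thom}, who showed that every mod $2$ class is realized by a map of a closed manifold, and that embeddings suffice in codimension one but in no higher codimension. Grant and Sz\H{u}cs \cite{GS1} proved that for $k>1$ immersions do not suffice either, nor do maps whose multi-singularities lie in a prescribed finite set. In \cite{GS2} they obtained the same conclusion for stratified sets with finitely many local models. Integral classes which are not immersed are studied by Crowley and Grant \cite{CG}.

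The two theorems about finite lists are proved by assembling a classifying space with one stratum for each local model, and showing that its cohomology grows too slowly. A stable multi-singularity has a polynomial normal form, so Corollary \ref{applications}(b) contains \cite[Theorem 1.3]{GS1}. But a bound on the degree or the density provides no finite list of models. For example, complete intersections of $k$ quadrics, in any number of variables, all have density at most $2^k$. They vary in continuous families and have symmetry groups of unbounded rank. A general rectifiable cycle has no local models at all.

In geometric measure theory, Thom's examples and Allard's regularity theorem \cite{All} give classes whose minimizers must have density greater than $1$ somewhere. Almgren, Browder, Caldini and De Lellis \cite{ABCD} and Caldini \cite{Cal} have determined how large a singular set topology can force, and Liu \cite{Liu1,Liu2} has shown that singularities of minimizers can persist on open sets of metrics. These results concern the dimension of the singular set. Ilmanen and White \cite{IW} gave a lower bound of $\sqrt2$, in all dimensions, for the density of certain topologically nontrivial minimizing hypercones. We know of no earlier result which forces large densities in a fixed codimension.

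Our starting point is the idea of Almgren \cite{Alm}, developed by Gromov \cite{Gro} and Guth \cite{Guth}, that a family of cycles carries a cohomology class. Here the family consists of the magnifications of $Z$ at the points of $N$. The difficulty is that every estimate must be independent of the dimension.

After some facts about density in Section 2, we define in Section 3 the cohomology class of a family of approximate cocycles on Gaussian space. In Section 4 we obtain such a family by intersecting $Z$ with random simplices. A bound on the density makes these cocycles stable under noise, so that they can be replaced by polynomials of bounded degree. The passage from area to noise stability is modelled on the case of hypersurfaces, due to Ledoux \cite{Led} and Kane \cite{Kane}.

Section 5 is the heart of the paper. There we deform a family of polynomials of bounded degree until it is described by vector bundles of bounded rank. This is a counterpart, for continuous families, of the regularity lemma for Gaussian polynomials of De and Servedio \cite{DS}; see also \cite{DMN,Jon}. Theorems \ref{main} and \ref{structure} are proved in Section 6, and Theorem \ref{growth} in Section 7.

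{\em From now on homology and cohomology have coefficients in $\Z_2$. The symbol $C_k$ denotes a constant depending only on $k$, which may change from line to line.}

\section{Density of cycles}

In this section we collect what we need from geometric measure theory, and prove Corollary \ref{applications}. We use the notation $F_r$ in $\R^n$ as well. Let $\omega_m$ be the volume of the unit $m$-ball. By Fubini's theorem
\begin{equation}\label{average}
F_r(\mu,p)=\int_0^\infty\frac{\mu(B_s(p))}{\omega_ms^m}\,d\lambda_r(s),
\end{equation}
where $\lambda_r$ is the probability measure proportional to $s^{m+1}e^{-s^2/2r^2}ds$.

\begin{lemma}\label{stationary}
If $\mu$ is the weight of a stationary $m$-varifold in $N$ whose density is at most $D$ at every point, then $\Theta(\mu)\le D$. If $\mu$ is the weight of a stationary cone in $\R^n$ with vertex $0$, then $F_r(\mu,p)\le F_1(\mu,0)$ for all $r$ and $p$.
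\end{lemma}

\begin{proof}
By the monotonicity formula \cite{All}, $e^{Cs}s^{-m}\mu(B_s(p))$ is nondecreasing for small $s$, where $C$ depends on $N$. Given $p_0$ and $\eps>0$, choose a small $s_0$ and use the inclusion $B_{s_0}(p)\subseteq B_{(1+\eps)s_0}(p_0)$ for $p$ near $p_0$. It shows that the ratio in (\ref{average}) is at most $(1+\eps)^m(D+\eps)$ for all such $p$ and all $s\le s_0$. The contribution of $s>s_0$ tends to zero with $r$, and $N$ is compact, so the first claim follows. For a cone we have $C=0$, and the ratio at any centre increases, as $s\to\infty$, to the constant ratio at the vertex.
\end{proof}

\begin{lemma}\label{charts}
Suppose that each $p_0\in N$ has a $C^1$ chart, isometric at $p_0$, in which $Z$ is contained in a rectifiable set $Y\subseteq\R^n$ with $F_r(\mu_Y,p)\le D$ for all $r$ and $p$. Then $\Theta(Z)\le D$.
\end{lemma}

\begin{proof}
The chart is $(1+\eps)$-bi-Lipschitz on a small ball. Comparing with $Y$ at the scale $(1+\eps)r$ gives $F_r(\mu_Z,p)\le(1+\eps)^{2m}D+o(1)$ as $r\to0$, uniformly for $p$ near $p_0$. Now use compactness.
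\end{proof}

The next formula has a constant which does not depend on $n$.

\begin{lemma}\label{crofton}
Let $\Sigma$ be a $k$-dimensional submanifold of the unit sphere of $\R^j$, and let $\Gamma\co\R^j\to\R^n$ be a matrix of independent standard Gaussians. Let $\zeta$ be a smooth map from an $m$-manifold to $\R^n$, with area measure $\mu$ (counted with multiplicity). Then
\[
\E\,\#\{(t,w)\mid t\in\Sigma,\ \Gamma t=\zeta(w)\}=\frac{2\vol\Sigma}{\vol S^k}\,F_1(\mu,0).
\]
\end{lemma}

\begin{proof}
Apply the Kac--Rice formula \cite[Chapter 6]{AW} to $\Gamma t-\zeta(w)$. The vector $\Gamma t$ is standard Gaussian, and is independent of the restriction of $\Gamma$ to $T_t\Sigma\subseteq t^\perp$. The expected absolute Jacobian is the Jacobian of $\zeta$ times the expected absolute determinant of a $k\times k$ Gaussian matrix. Hence the left side is $\vol\Sigma\cdot F_1(\mu,0)$ times a constant depending only on $k$. The constant is found by taking $\Sigma=S^k$ and $\zeta$ linear.
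\end{proof}

\begin{proof}[Proof of Corollary \ref{applications}]
Area-minimizing cycles are stationary, and reduction mod $2$ does not increase the area measure. So (a) follows from Lemma \ref{stationary}. Part (c) follows from (a), because subvarieties of a K\"ahler manifold are stationary and their density is their multiplicity \cite{Thie}.

For (b), let $Y$ be the real locus of a variety of dimension $m$ and degree at most $D$. Almost surely the ellipsoid $\Gamma(S^k)$ meets $Y$ only at smooth points of the variety, and transversally. By B\'ezout's theorem there are at most $2D$ such points, so $F_1(\mu_Y,0)\le D$ by Lemma \ref{crofton}. Affine changes of coordinates preserve the degree. Therefore the same bound holds at all centres and scales, and the charts can be made isometric at a given point. Lemma \ref{charts} now applies.
\end{proof}

Finally we need to replace a cycle by a smooth singular cycle, whose area measure we count with multiplicity.

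\begin{lemma}\label{approx}
Fix $r$. If $\sup_pF_r(\mu_Z,p)<D$, then the same inequality holds for some smooth singular cycle homologous to $Z$.
\end{lemma}

\begin{proof}
Embed $N$ isometrically in a Euclidean space. By the mod $2$ polyhedral approximation theorem \cite[4.2.20, 4.2.21, 4.2.26]{Fed}, $Z$ is a flat limit of polyhedral chains in shrinking neighbourhoods of $N$, whose masses tend to that of $Z$ and whose boundary masses tend to zero. Close them up by the isoperimetric inequality and project them to $N$. We get smooth singular cycles, eventually homologous to $Z$, which converge to $Z$ in the flat norm with convergence of masses. By lower semicontinuity of mass, their area measures converge weakly to $\mu_Z$. Hence $F_r(\,\cdot\,,p)$ converges uniformly in $p$.
\end{proof}

\section{Cocycles on Gaussian space}

Our aim in this section is to attach a cohomology class to a family of functions which are nearly cocycles. Let $H$ be a finite dimensional Euclidean space. All probabilities and $L^\nu$ norms on powers of $H$ refer to the standard Gaussian measure.

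Let $C^j(H)$ be the group of measurable functions $H^{j+1}\to\Z_2$, modulo null sets, and let $|a|$ be the probability that $a=1$. Put $\delta a=\sum_i a\circ d_i$, where $d_i$ omits the $i$-th variable. If $\delta a=0$ and $j>0$, then by Fubini's theorem the cochain $a'=a(y,\,\cdot\,)$ satisfies $\delta a'=a$ and $|a'|\le|a|$ for a suitable $y\in H$. (This coning argument is standard; compare \cite{Gro}.) If $\delta a=0$ and $j=0$, then $a$ is constant.

For a finite simplicial complex $B$, consider the double complex $C^i(B;C^j(H))$. Its total differential is $d=\partial+\delta$, where $\partial$ is the simplicial coboundary. For an element $u$ with components $u^{i,j}$, let $|u|$ be the maximum of $|u^{i,j}(\sigma)|$ over all components and simplices. Put $A=(k+3)^{k+1}$.

\begin{lemma}\label{fill}
If $u$ has total degree at most $k+1$, and $du=0$ and $|u|<1/A$, then $u=dv$ with $|v|\le A|u|$.
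\end{lemma}

\begin{proof}
Let $u^{i,j}$ be the nonzero component with least $i$, so that $\delta u^{i,j}=0$. If $j>0$, write $u^{i,j}=\delta v$ with $|v|\le|u|$, and replace $u$ by $u+dv$. This increases $i$, and multiplies $|u|$ by at most $k+3$. After at most $k+1$ steps only the component with $j=0$ remains. Its values are constant functions with $|\cdot|<1$, so they vanish.
\end{proof}

Put $\nu=2k+4$. The {\em defect} of a real function $g\in L^\nu(H^{k+1})$ is
\begin{equation}\label{defect}
\Psi(g)=\E(g^2-1)^2+\E\Big(\prod_{i=0}^{k+1}g\circ d_i-1\Big)^2 .
\end{equation}
It vanishes when $g=(-1)^c$ with $\delta c=0$. Let $[g]\in C^k(H)$ be the indicator function of $\{g<0\}$. The probability that $|g|<1/2$ is at most $2\Psi(g)$, and the product in (\ref{defect}) is nonpositive wherever $\delta[g]=1$. Hence
\begin{equation}\label{round}
|\delta[g]|\le\Psi(g),\qquad |[g]+[g']|\le2\Psi(g)+4\|g-g'\|_2^2 .
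\end{equation}

Put $\eps_0=1/(30A^2)$. Let $B$ be a compact polyhedron, and let $g\co B\to L^\nu(H^{k+1})$ be continuous with $\Psi(g_b)<\eps_0$ for all $b$. Triangulate $B$ so finely that $\|g_b-g_{b'}\|_2^2<\eps_0$ whenever $b$ and $b'$ lie in a common simplex. The values $[g_b]$ at the vertices form an element $c$ of bidegree $(0,k)$, and $|dc|\le6\eps_0$ by (\ref{round}). Applying Lemma \ref{fill} to $dc$, we find a cocycle $u$ of total degree $k$ with $|u+c|\le6A\eps_0$.

Call a cocycle $u$ {\em close} to $g$ if $|u+c|<1/(2A)$. We have just seen that close cocycles exist, and by Lemma \ref{fill} any two of them differ by a coboundary. For almost every $y\in H$, evaluating $u^{k,0}$ at $y$ gives an ordinary simplicial $k$-cocycle. Its class is almost surely independent of $y$, because $\delta u^{k,0}=\partial u^{k-1,1}$. It does not change if $dv$ is added to $u$, because $(dv)^{k,0}=\partial v^{k-1,0}$. We denote this class by
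\[
\kappa(g)\in H^k(B).
\]

\begin{lemma}\label{natural}
The class $\kappa(g)$ is independent of the triangulation and natural for maps $B'\to B$. It is invariant under homotopies through families with $\Psi<\eps_0$. It does not change when $g$ is composed with the orthogonal projection from a larger Euclidean space onto $H$.
\end{lemma}

\begin{proof}
Let $\psi$ be a simplicial approximation to $\phi\co B'\to B$ on a fine triangulation of $B'$. For each vertex $b$, the points $\phi(b)$ and $\psi(b)$ lie in a common simplex. If $|u+c|\le6A\eps_0$, then (\ref{round}) shows that $\psi^*u$ is close to $g\circ\phi$, since $6A\eps_0+6\eps_0<1/(2A)$. This proves naturality, and the case where $\phi$ is the identity gives independence of the triangulation. Homotopy invariance follows by considering $B\times[0,1]$. Composition with a projection takes close cocycles to close cocycles.
\end{proof}

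We shall also allow $H$ to be a Euclidean vector bundle over $B$, and $g_b$ a continuous family of polynomials of bounded degree on the spaces $H_b^{k+1}$. To define $\kappa(g)$, embed $H$ isometrically in a trivial bundle and compose with the projection onto $H$. Two embeddings $\iota_0$ and $\iota_1$ are joined by $\cos\theta\,\iota_0\oplus\sin\theta\,\iota_1$. So the result is well defined, and Lemma \ref{natural} continues to hold.

\section{The intersection cocycle}

We now show that a class of bounded density has the form $\kappa(g)$, where $g$ is a family of polynomials of bounded degree.

\begin{prop}\label{cocycle}
Let $x\in H^k(N)$ satisfy $\Theta(x)<D$, where $D\ge1$, and let $0<\theta<1$. Then there is a Euclidean space $H$ and a continuous family $f_b=(-1)^{c_b}$, $b\in N$, with $c_b\in C^k(H)$ and $\delta c_b=0$, such that $\kappa(f)=x$ and
\begin{equation}\label{noise}
\Pr\big[f_b(y_0,\ldots,y_k)\ne f_b(y_0,\ldots,y_i\cos\theta+z\sin\theta,\ldots,y_k)\big]\le C_kD\theta
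\end{equation}
for all $b$ and $i$. Here $y_0,\ldots,y_k,z$ are independent Gaussian vectors in $H$.
\end{prop}

\begin{proof}
Choose a metric and a cycle $Z$ realizing $x$ with $\Theta(Z)<D$. Embed $TN$ isometrically in a trivial bundle $N\times H$, and let $\pi_b\co H\to T_bN$ be the projection. Choose $R$ so large that a Gaussian $n\times(k+2)$ matrix has Hilbert--Schmidt norm less than $R$ with probability at least $1-\theta$. Let $\phi$ be a radial diffeomorphism of $T_bN$ onto its open ball of radius $2R$, equal to the identity on the ball of radius $R$. Put
\[
e_b(y)=\exp_b\big(r\phi(\pi_by)\big).
\]
We take $r$ so small that each $e_b\co H\to N$ is a submersion, that $\exp_b^{-1}$ at most doubles $m$-dimensional areas on $B_{Rr}(b)$, and that $\sup_pF_r(\mu_Z,p)<D$. Any sufficiently small $r$ will do. By Lemma \ref{approx} we may then assume that $Z$ is a smooth singular cycle. Let $\mu_b$ be the area measure of the part of $Z$ in $B_{Rr}(b)$, pulled back to $T_bN$ by $v\mapsto\exp_b(rv)$. Then
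\begin{equation}\label{area}
F_1(\mu_b,0)\le2D .
\end{equation}

Let $S^j_+$ be the spherical simplex of unit vectors in $\R^{j+1}$ with nonnegative coordinates. A smooth $i$-simplex $\sigma$ in $N$ and a point $y\in H^{j+1}$ determine a prism
\[
\sigma\times S^j_+\to N,\qquad (b,t)\mapsto e_b(t_0y_0+\cdots+t_jy_j).
\]
For fixed $(b,t)$ this is a submersion as a function of $y$. So for almost every $y$, all faces of the prism are transverse to all faces of the simplices of $Z$. When $i+j=k$, let $u^{i,j}(\sigma)(y)$ be the number of intersection points mod $2$. When $i+j=k+1$ the intersection is a compact $1$-manifold, and counting its endpoints gives $du=0$.

Define $c_b=u^{0,k}(b)$, so that $\delta c_b=0$. Fix $b_0$. For almost every $y$, transversality makes $c_b(y)$ constant for $b$ near $b_0$. Hence $f$ is continuous, by dominated convergence. Similarly, if $j<k$, then for almost every $y\in H^{j+1}$ the corresponding $j$-simplex misses $Z$ for all $b$ near $b_0$. So $b_0$ has a neighbourhood such that, with probability at least $1-1/(3A)$, it misses $Z$ for all $b$ in that neighbourhood. It follows that $u$ is close to $f$ on any sufficiently fine smooth triangulation of $N$. Now $u^{k,0}$, evaluated at $y$, counts intersections with $Z$ after applying the map $b\mapsto e_b(y)$. This map is homotopic to the identity, so $\kappa(f)=x$.

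It remains to prove (\ref{noise}); by symmetry take $i=0$. Consider the map
\[
[0,\theta]\times S^k_+\to N,\qquad
(\varphi,t)\mapsto e_b\big(t_0\cos\varphi\,y_0+t_0\sin\varphi\,z+t_1y_1+\cdots+t_ky_k\big).
\]
Count endpoints once more. If the two values of $f_b$ differ, then almost surely the image of $[0,\theta]\times\partial S^k_+$ meets $Z$. The face $t_0=0$ has image of dimension less than $k$, and almost surely misses $Z$. The other faces sweep out a $k$-dimensional set $\Sigma$ of points $(t_0\cos\varphi,t_0\sin\varphi,t_1,\ldots,t_k)$ in the unit sphere of $\R^{k+2}$, and $\vol\Sigma\le C_k\theta$. Let $\Gamma$ be the Gaussian matrix with columns $\pi_by_0,\pi_bz,\pi_by_1,\ldots,\pi_by_k$. Outside an event of probability at most $\theta$, the set $\Gamma(\Sigma)$ lies in the ball of radius $R$. By Lemma \ref{crofton} and (\ref{area}), the probability that it meets the pullback of $Z$ in that ball is at most $C_kD\theta$.
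\end{proof}

Let $\Pi_j$ be the orthogonal projection onto the Hermite polynomials of degree $j$ on a Gaussian space, and put $\mathcal U_\rho=\sum_j\rho^j\Pi_j$. For $\rho=\cos\theta$ one has $\mathcal U_\rho f(y)=\E_z f(y\cos\theta+z\sin\theta)$. We need to approximate this operator in $L^\nu$ rather than $L^2$. The method of the next lemma is known; compare \cite{MN,EI}.

\begin{lemma}\label{stein}
Given $0<\rho<1$ and $\eps>0$, there are real numbers $s_0,\ldots,s_\ell$ such that $\mathcal U_\rho-\sum_{j\le\ell}s_j\Pi_j$ has norm at most $\eps$ on $L^\nu$, for Gaussian spaces of every dimension.
\end{lemma}

\begin{proof}
The operator $\mathcal U_{e^{-t}}$ is a contraction on $L^2$ for $\operatorname{Re}t\ge0$, and on $L^\infty$ for real $t\ge0$. By Stein's interpolation argument \cite[Chapter III, Theorem 1]{Ste}, it is a contraction on $L^\nu$ for $|\arg t|<\pi/\nu$. The corresponding values $e^{-t}$, together with $0$, form an open set containing $[0,1)$. Inside it choose a convex open neighbourhood of $[0,\rho]$, symmetric about the real axis. Let $\psi$ be the conformal map from the unit disc onto this neighbourhood with $\psi(0)=0$ and $\psi'(0)>0$. It has real coefficients, and $\psi(w_0)=\rho$ for some $0<w_0<1$.

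On polynomials, which are dense, expand $\mathcal U_{\psi(w)}=\sum_iw^iS_i$. Each $S_i$ is a real linear combination of $\Pi_0,\ldots,\Pi_i$, and has norm at most $1$ by Cauchy's estimate. Put $w=w_0$ and truncate the series.
\end{proof}

\begin{cor}\label{polynomial}
Given $k$ and $D$, there is an integer $\ell$ with the following property. Every $x\in H^k(N)$ with $\Theta(x)\le D$ equals $\kappa(g)$ for a continuous family of polynomials $g_b$ of degree at most $\ell$, with $\|g_b\|_2\le2$ and $\Psi(g_b)\le\eps_0/2$.
\end{cor}

\begin{proof}
By H\"older's inequality there is a number $0<\eps<1$, depending only on $k$, such that $\Psi(g)\le\eps_0/2$ whenever $\|g-f\|_\nu\le\eps$ and $\Psi(f)=0$. Take $f$ from Proposition \ref{cocycle}, applied with $D+1$. Changing the variables one at a time in (\ref{noise}) gives
\[
\|f_b-\mathcal U_{\cos\theta}f_b\|_\nu^\nu\le C_k(D+1)\theta .
\]
Choose $\theta$, depending only on $k$ and $D$, so that this is at most $(\eps/2)^\nu$. By Lemma \ref{stein} we obtain $g_b=\sum_{j\le\ell}s_j\Pi_jf_b$ with $\|g_b-f_b\|_\nu\le\eps$. The linear homotopy from $f$ to $g$ shows that $\kappa(g)=x$.
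\end{proof}

\section{Families of tensors}

This section contains the main step of the proof, which is a statement of multilinear algebra with parameters.

A {\em contraction} of a finite list of tensors is the number obtained by matching all their slots in pairs and taking the inner product in each pair. We never allow two slots of the same list entry to be matched. Two entries are {\em neighbours} if some slot of one is matched to a slot of the other. Tensors of order zero enter as scalar factors. We write $\|X\|$ for the Euclidean norm. If $I$ is a set of slots of $X$, then $\|X\|_I$ is the operator norm of $X$ viewed as a linear map from the slots in $I$ to the remaining ones.

\begin{lemma}\label{network}
A contraction of $X_1,\ldots,X_s$ has absolute value at most $\prod_i\|X_i\|$. Suppose that $X_1$ has at least two neighbours, and let $I$ be the set of its slots matched to one of them. Then the factor $\|X_1\|$ can be replaced by $\|X_1\|_I$.
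\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, contracting two tensors along any slots gives a tensor whose norm is at most the product of their norms. This proves the first claim. For the second, let $X_2$ be the chosen neighbour, and merge $X_3,\ldots,X_s$ into one tensor $Y$. The contraction is then the trace of a product of three matrices $X_1$, $X_2$ and $Y$, and is bounded by $\|X_1\|_I\|X_2\|\|Y\|$.
\end{proof}

A {\em type of order $d$} consists of a compact Lie group $G$ and finite dimensional orthogonal representations $W_0,\ldots,W_d$. For a Euclidean space $H$ put
\[
\mathcal T(H)=\bigoplus_{j=0}^d W_j\otimes H^{\otimes j}.
\]
An element $T=(T_0,\ldots,T_d)$ has {\em components} $T_w\in H^{\otimes j}$, for $w$ in an orthonormal basis of $W_j$. A {\em contraction polynomial} $\Psi$ is a fixed finite linear combination of contractions of components, with repetitions allowed. It is a function on $\mathcal T(H)$ for all $H$ at once, and is compatible with isometric inclusions $H\subseteq H''$. We only consider contraction polynomials which are $G$-invariant.

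A {\em family} over a compact polyhedron $B$ consists of a principal $G$-bundle $P$, a Euclidean vector bundle $H$, and a continuous section $T$ of the associated bundle with fibres $\mathcal T(H_b)$. There is no restriction on the rank of $H$. An {\em invariant} for $(\Psi,\eps)$ is a rule $\kappa$ which assigns a class $\kappa(T)\in H^k(B)$ to each family with $\Psi(T)<\eps$ everywhere. It is required to be natural under pullback, and unchanged by isometric inclusions of $H$ in larger bundles. It is then invariant under homotopies within $\{\Psi<\eps\}$.

\begin{prop}\label{tensors}
Fix a type, a contraction polynomial $\Psi$, an invariant $\kappa$ for $(\Psi,\eps)$, and numbers $\eps'<\eps$ and $L\ge1$. Then there are compact Lie groups $G_1,\ldots,G_l$ and classes $y_i\in H^k(BG_i)$ with the following property. For every family with $\|T\|\le L$ and $\Psi(T)\le\eps'$, the base is a union of subpolyhedra $B_1,\ldots,B_l$ such that $\kappa(T)|_{B_i}$ is pulled back from $y_i$.
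\end{prop}

\begin{proof}
We use induction on $d$. A finite open cover of $B$ can be shrunk to a cover by subpolyhedra with the same index set. So we may at any time pass to one member of an open cover, provided that its index set is finite and depends only on the fixed data.

Suppose $d=0$. We can then take $H=0$. Cover the compact invariant set $\{w\in W_0\mid\|w\|\le L,\ \Psi(w)\le\eps'\}$ by finitely many invariant tubular neighbourhoods of orbits $Gw_i$, all contained in $\{\Psi<\eps\}$. Where $T$ lies in the $i$-th of these, it is homotopic to a section of $P\times_GGw_i$. Such a section is the same as a reduction of $P$ to the stabilizer $G_i$ of $w_i$. On families of this form $\kappa$ is a characteristic class of principal $G_i$-bundles, so it comes from $H^k(BG_i)$.

Now let $d>0$ and $W=W_d$. Let $0<\delta<1$ be a small number, to be fixed in Step 4. If $d=1$, put $R=T_1$ and $S=S'=0$, and go to Step 3.

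\smallskip
{\em Step 1: splitting off a regular part.} Let $I$ run through the nonempty proper subsets of $\{1,\ldots,d\}$. View $R\in W\otimes H^{\otimes d}$ as a linear map $H^{\otimes I}\to W\otimes H^{\otimes I^c}$, and let $\|R\|_\square$ be the largest of the operator norms of these maps. The dual norm is
\[
\|S\|_*=\min\Big\{\sum_I\|S_I\|_{I,1}\ \Big|\ S=\sum_IS_I\Big\},
\]
where $\|\cdot\|_{I,1}$ is the sum of the singular values of the $I$-th map. (For the use of dual norms in decompositions of this kind, see \cite{Gow}.)

For $\eta>0$, let $R_\eta$ be the nearest point to $T_d$ in the convex set $\{\|\cdot\|_\square\le\eta\}$, and put $S_\eta=T_d-R_\eta$. These are continuous sections. The point $R_\eta$ maximizes $\langle S_\eta,\,\cdot\,\rangle$ on the convex set, so $\langle S_\eta,R_\eta\rangle=\eta\|S_\eta\|_*$. In particular $\|R_\eta\|,\|S_\eta\|\le L$. Moreover
\[
\|S_{\eta/2}\|^2\ge\|S_\eta\|^2+2\langle S_\eta,R_\eta-R_{\eta/2}\rangle\ge\|S_\eta\|^2+\eta\|S_\eta\|_* .
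\]
Hence at each point of $B$, one of the values $\eta=2^{-i}\delta$ with $0\le i\le L^2/\delta$ satisfies the open condition $\eta\|S_\eta\|_*<\delta$. Passing to a member of a cover, we fix $\eta$ and obtain
\[
T_d=S+R,\qquad\|R\|_\square\le\eta\le\delta,\qquad\|S\|_*<\delta/\eta .
\]

\smallskip
{\em Step 2: factoring the other part.} Write $S=\sum_IS_I$ continuously, with $\sum_I\|S_I\|_{I,1}<\delta/\eta$. This can be done locally, and the condition is convex, so it can be done globally by a partition of unity. Let $\sigma_1\ge\sigma_2\ge\cdots$ be the singular values of $S_I$, continued by zeros, and put $\sigma_0=\infty$ and $\tau=4^{-d}\eta\delta$. The open sets
\[
\{\sigma_q>\sigma_{q+1},\ \sigma_{q+1}<\tau\},\qquad0\le q\le4^d/\eta^2,
\]
cover $B$, as one sees by letting $q$ count the singular values which are at least $\tau$. So we may fix such a number $q=q_I$ for each $I$. The singular vectors belonging to $\sigma_1,\ldots,\sigma_q$ then span a subbundle $E_I\subseteq H^{\otimes I}$ of rank $q_I$.

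For an orthonormal frame $X_{I,1},\ldots,X_{I,q_I}$ of $E_I$, put $Y_{I,a}=S_I(X_{I,a})$ and
\begin{equation}\label{factor}
S'=\sum_I\sum_aX_{I,a}\otimes Y_{I,a},
\end{equation}
where the slots of $X_{I,a}$ are placed in the positions $I$. This does not depend on the frames. The part of $S_I$ which has been discarded has squared norm at most $\tau\delta/\eta=4^{-d}\delta^2$. Therefore $\|S-S'\|\le\delta$, and also $\|S'\|_*\le\delta/\eta$. By duality, for unit vectors $w,w'\in W$ and any permutation $\pi$ of the slots,
\begin{equation}\label{orthogonal}
|\langle R_w,\pi S'_{w'}\rangle|\le\|R\|_\square\|S'\|_*\le\delta .
\end{equation}

\smallskip
{\em Step 3: a standard model for $R$.} Let $\mathfrak S_d$ be the symmetric group, and put $V=W\otimes\R[\mathfrak S_d]$. The map $\hat R\co V\to H^{\otimes d}$ given by $w\otimes\pi\mapsto\pi R_w$ commutes with $\mathfrak S_d$. Hence so does $\Lambda=(\hat R^*\hat R)^{1/2}$, which is a continuous section of $P\times_G\operatorname{End}(V)$.

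Let $H_0=W\oplus\R^{d-1}$, and let $e_1,\ldots,e_{d-1}$ be the standard basis of $\R^{d-1}$. The formula
\[
\iota_0(w\otimes\pi)=\pi(w\otimes e_1\otimes\cdots\otimes e_{d-1})
\]
defines a $(G\times\mathfrak S_d)$-equivariant isometric embedding of $V$ in $H_0^{\otimes d}$. Fix an integer $M\ge L^2/\delta^2$, and let $H'$ be the direct sum of $M$ copies of $H_0$. Let $\iota\co V\to H'^{\otimes d}$ be $M^{-1/2}$ times the sum of the $M$ copies of $\iota_0$. This is again an equivariant isometric embedding. For nonempty proper $I$ the matrix of $\iota v$ is block diagonal, so $\|\iota v\|_I\le M^{-1/2}\|v\|$. We also write $H'$ for the bundle $P\times_GH'$.

Define $\tilde R\in W\otimes H'^{\otimes d}$ by $\tilde R_w=\iota\Lambda(w\otimes1)$. It is a linear and $G$-equivariant function of $\Lambda$. Since $\pi\tilde R_w=\iota\Lambda(w\otimes\pi)$, we have
\begin{equation}\label{gram}
\langle\tilde R_w,\pi\tilde R_{w'}\rangle=\langle R_w,\pi R_{w'}\rangle,\qquad\|\tilde R_w\|_I\le\delta
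\end{equation}
for unit vectors $w$ and $w'$.

\smallskip
{\em Step 4: the homotopy.} First deform $T_d=S+R$ linearly to $S'+R$. Then replace $H$ by $H\oplus H'$, and deform $T_d$ through
\[
S'+R^\theta,\qquad R^\theta=\cos\theta\,R+\sin\theta\,\tilde R,\qquad0\le\theta\le\pi/2 .
\]
The tensors $T_j$ with $j<d$ are left alone. We claim that $\Psi$ changes by $O(\delta)$, with a constant depending only on $\Psi$ and $L$.

For the first deformation this follows from Lemma \ref{network}. For the second, note that $\|R^\theta\|\le L$ and $\|S'\|\le L+1$. By (\ref{gram}) and the orthogonality of $H$ and $H'$, the inner products $\langle R^\theta_w,\pi R^\theta_{w'}\rangle$ do not depend on $\theta$, and $\|R^\theta_w\|_I\le\delta$ for all nonempty proper $I$. Expand each contraction in $\Psi$ multilinearly in $S'$ and $R^\theta$, treating each component of $S'$ as a single tensor. There are three kinds of terms.

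If some entry $R^\theta_w$ has two or more neighbours, then the term is $O(\delta)$ by Lemma \ref{network}. Otherwise each entry $R^\theta_w$ has a single neighbour. That neighbour must have order $d$, since no tensor has higher order, and so the pair splits off as a scalar factor. If one such neighbour is a component of $S'$, then the term is $O(\delta)$ by (\ref{orthogonal}). In the remaining terms the entries $R^\theta_w$, if there are any, are paired with each other, and these terms are independent of $\theta$. This proves the claim.

We now fix $\delta$ so that $\Psi\le\eps''=(\eps+\eps')/2$ throughout. In particular the homotopy does not change $\kappa$.

\smallskip
{\em Step 5: the induction.} Let $G'=G\times\prod_IO(q_I)$. The bundle $P$ and the frame bundles of the $E_I$ combine to give a principal $G'$-bundle. The data
\[
T'=\big(T_0,\ldots,T_{d-1},\ (X_{I,a}),\ (Y_{I,a}),\ \Lambda\big)
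\]
form a family, with the original bundle $H$, for a type of order $d-1$ with group $G'$. Here $\Lambda$ counts as a tensor of order zero. The type, and a bound for $\|T'\|$, depend only on the fixed data and on the finitely many choices of $\eta$ and $(q_I)$.

The end of the homotopy is $\Phi(T')=(T_0,\ldots,T_{d-1},S'+\tilde R)$, where $S'$ is given by (\ref{factor}) and $\tilde R_w=\iota\Lambda(w\otimes1)$. These formulas define an equivariant map $\Phi$ from all elements of the new type to $\mathcal T(H\oplus H')$. We check that $\Psi\circ\Phi$ is a contraction polynomial. On expanding it, a term vanishes if a slot of $\tilde R$ is matched with a slot lying in $H$. In the other terms the copies of $\tilde R$ contract to a polynomial in $\Lambda$, and what remains is a contraction of the other components of $T'$. No two slots of one copy of $X_{I,a}$ or $Y_{I,a}$ are matched, because they are slots of one copy of $T_d$.

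Thus $\kappa\circ\Phi$ is an invariant for $(\Psi\circ\Phi,\eps)$. Our family satisfies $\Psi(\Phi(T'))\le\eps''$ and $\kappa(\Phi(T'))=\kappa(T)$. Apply the inductive hypothesis for each choice of $\eta$ and $(q_I)$, and concatenate the resulting lists.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{structure}}

We recall the description of Gaussian polynomials by tensors \cite[Chapter 3]{Jan}. A tensor $X$ of order $j$ on a Gaussian space defines a Hermite polynomial $I_j(X)$, by pairing $X$ with the $j$-th Wick power of the variable. Every polynomial is a finite sum $\sum_jI_j(X_j)$ for unique symmetric tensors $X_j$, and its squared $L^2$ norm is $\sum_jj!\|X_j\|^2$. By Wick's formula, the expectation of a product of polynomials $I_j(X)$ is the sum of all the contractions, in the sense of Section 5, of the tensors concerned.

\begin{proof}[Proof of Theorem \ref{structure}]
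Take $\ell$ from Corollary \ref{polynomial}. Consider the type of order $\ell$ with trivial group and $W_j=(\R^{k+1})^{\otimes j}$. Since $W_j\otimes H^{\otimes j}=(H^{k+1})^{\otimes j}$, an element $T\in\mathcal T(H)$ defines a polynomial $g_T=\sum_jI_j(T_j)$ on $H^{k+1}$. By Wick's formula the defect (\ref{defect}) of $g_T$ is a contraction polynomial in $T$. By Section 3, the rule $T\mapsto\kappa(g_T)$ is an invariant for $(\Psi,\eps_0)$.

If $\Theta(x)\le D$, then Corollary \ref{polynomial} gives a family over $N$ with $\|T\|\le2$, $\Psi(T)\le\eps_0/2$ and $\kappa(g_T)=x$. Apply Proposition \ref{tensors}, and let $U_i$ be an open neighbourhood of $B_i$ which deformation retracts onto it.
\end{proof}

Theorem \ref{structure} gives obstructions in terms of the Steenrod algebra $\mathcal A$.

\begin{cor}\label{relation}
Given $k$ and $D$, there is an integer $s$ with the following property. For any homogeneous operations $\vartheta_1,\ldots,\vartheta_s\in\mathcal A$ there is a nonzero polynomial $\alpha$ over $\Z_2$ such that $\alpha(\vartheta_1x,\ldots,\vartheta_sx)=0$ for every class $x$ of degree $k$, in any closed manifold, with $\Theta(x)\le D$.
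\end{cor}

\begin{proof}
By Venkov's theorem (see \cite[Corollary 2.2]{Qui}), which is also the key input in \cite{GS1}, each algebra $H^*(BG_i)$ is finitely generated. Let $s$ exceed the number of generators of each of them. Then $\vartheta_1y_i,\ldots,\vartheta_sy_i$ satisfy a nonzero homogeneous relation $\alpha_i$. The class $\alpha_i(\vartheta_1x,\ldots,\vartheta_sx)$ vanishes on $U_i$. Since the $U_i$ cover $N$, the product of these classes is zero, and we take $\alpha=\alpha_1\cdots\alpha_l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $s$ from Corollary \ref{relation}. Let $Q_j\in\mathcal A$ be the Milnor primitives, which are derivations with $Q_jt=t^{2^{j+1}}$ on classes of degree one. For $x=\sum_it_{i1}\cdots t_{ik}$ in $H^*((\RP^\infty)^{ks})$ we have
\[
\frac{\partial(Q_jx)}{\partial t_{i1}}=t_{i2}\cdots t_{ik}\sum_{l=2}^kt_{il}^{2^{j+1}-1},\qquad0\le j<s,\quad1\le i\le s .
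\]
Since $k>1$, these entries are nonzero. Entries with different $i$ involve disjoint sets of variables, and entries with different $j$ have different degrees. So the terms of the determinant have distinct multidegrees, and the determinant is nonzero. By the Jacobian criterion, $Q_0x,\ldots,Q_{s-1}x$ are algebraically independent. Therefore $\alpha(Q_0x,\ldots,Q_{s-1}x)$ is nonzero, and remains so on $(\RP^a)^{ks}$ when $a$ is large. On that manifold $\Theta(x)>D$.

Suppose next that $k=2k'$ with $k'>1$. Form the analogous sum of products of generators in $H^k((\CP^\infty)^{k's})$. It restricts to $x^2$ on $(\RP^\infty)^{k's}$, where $x$ is the above class of degree $k'$. Replacing each $Sq^i$ by $Sq^{2i}$ in an expression for $Q_j$ gives an operation which sends $x^2$ to $(Q_jx)^2$. These squares are algebraically independent, so the same argument applies to $(\CP^a)^{k's}$.

Finally let $k>2$ be arbitrary. By Serre's theorem \cite{Ser}, $H^*(K(\Z,k))$ is a polynomial algebra on infinitely many classes $Sq^I\iota$. Apply Corollary \ref{relation} to $s$ of these operations, obtaining a nonzero class $\alpha$ in the cohomology of $K(\Z,k)$. As in \cite[Section 3]{GS1}, embed a finite skeleton on which $\alpha$ is nonzero in a Euclidean space of high dimension, and let $N$ be the boundary of a smooth regular neighbourhood. Then $N$ is orientable, and its map to the skeleton is highly connected, so $\alpha$ is nonzero on $N$. The pullback of $\iota$ is the required class.
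\end{proof}

\section{Proof of Theorem \ref{growth}}

The upper bound is attained by a smooth version of Poincar\'e's dual cells.

\begin{proof}[Proof of the upper bound]
Choose a smooth triangulation of $N$ and a simplicial cocycle $c$ representing $x$. For each vertex $v$, choose a smooth function $\phi_v$ which differs by less than $1/(2n+2)$ from the barycentric coordinate of $v$. By Sard's theorem we may add small constants so that, for each set $\sigma$ of vertices, zero is a regular value of
\[
\phi_\sigma=(\phi_v)_{v\in\sigma}\co N\to\R^\sigma/\R(1,\ldots,1).
\]
Let $\sigma(p)$ be the set of vertices $v$ for which $\phi_v(p)$ is maximal. Each of them has positive barycentric coordinate at $p$, so $\sigma(p)$ is a simplex. The set $N_\sigma=\{p\mid\sigma(p)\supseteq\sigma\}$ is a manifold with corners, of codimension $\dim\sigma$. Its boundary is the union of the $N_\tau$ such that $\sigma$ is a facet of $\tau$. Hence $Z=\sum_{\dim\sigma=k}c(\sigma)N_\sigma$ is a cycle. A generic piecewise smooth homotopy from the $\phi_v$ to the barycentric coordinates gives a homology from $Z$ to the classical dual cycle of $c$. So $Z$ realizes $x$.

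We choose the metric so that, at every point $p$, the differential of $\phi_{\sigma(p)}$ is a Riemannian submersion. Near $p_0$ this is achieved by making $\phi_{\sigma(p_0)}$ a Riemannian submersion, since $\sigma(p)\subseteq\sigma(p_0)$ there. The condition is affine in the dual metric, so the local choices can be patched by a partition of unity.

Let $Y_j\subseteq\R^{j+1}/\R(1,\ldots,1)$ be the cone on which the largest coordinate occurs at least $k+1$ times. In a chart which is isometric at $p_0$, the cycle $Z$ is contained in $Y_j\times\R^{n-j}$, where $j=\dim\sigma(p_0)\le n$. The cone $Y_j$ is stationary, because along each face of codimension one its $k+2$ sheets are permuted by a symmetric group, and so their conormals sum to zero. By Lemmas \ref{stationary} and \ref{charts}, it remains to bound $F_1(\mu_{Y_j},0)$ for $k\le j\le n$.

Let $\gamma$ and $\Phi$ be the standard normal density and distribution functions. Integrating over the top-dimensional faces gives
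\[
F_1(\mu_{Y_j},0)=\binom{j+1}{k+1}\sqrt{k+1}\,(2\pi)^{k/2}\int_\R\gamma^{k+1}\Phi^{j-k}\,dt .
\]
The $(k+1)$-st largest of $j+1$ independent standard Gaussians, say $\xi$, has density $(k+1)\binom{j+1}{k+1}(1-\Phi)^k\Phi^{j-k}\gamma$. Since $\gamma(t)\le C(1+|t|)(1-\Phi(t))$ for an absolute constant $C$, we obtain
\[
F_1(\mu_{Y_j},0)\le C_k\,\E(1+|\xi|)^k\le C_k(\log n)^{k/2}.\qedhere
\]
\end{proof}

For the lower bound we prove an explicit form of Theorem \ref{structure} in codimension two. Let $w\in H^2(BPO(q))$ be the obstruction to lifting the structure group from $PO(q)=O(q)/\{\pm1\}$ to $O(q)$.

\begin{prop}\label{projective}
There is an absolute constant $C$ such that for each $D\ge1$ some integer $L\le e^{CD^2}$ has the following property. If $x\in H^2(N)$ and $\Theta(x)<D$, then $N$ is covered by $L$ open sets, on each of which $x$ is pulled back from $w\in H^2(BPO(q))$ for some $q\le L$.
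\end{prop}

\begin{proof}
Fix a metric for which some cycle realizing $x$ has density less than $D$. Choose finitely many small closed convex balls $B_i$, and open sets $V_i$ covering $N$ with $\overline{V_i}\subseteq\operatorname{int}B_i$. Carry out the construction of Proposition \ref{cocycle}, with $r$ so small that $e_b(H)\subseteq B_i$ for $b\in V_i$. We take $\theta$ to be a small constant multiple of $1/D$, so that the probability in (\ref{noise}) is at most $1/8$.

Nonempty intersections of the $B_i$ are contractible. By Poincar\'e duality there are smooth chains $Y_i$ and $X_{ij}$ such that $\partial Y_i=Z$ modulo chains outside $B_i$, and $\partial X_{ij}=Y_i+Y_j$ modulo chains outside $B_i\cap B_j$. On a triple intersection, $X_{ij}+X_{jl}+X_{il}$ represents a multiple $x_{ijl}$ of the fundamental class, and $(x_{ijl})$ is a \v{C}ech cocycle representing $x$. For $b\in V_i$, let $K_i(y,y')=\pm1$ record the parity of the intersection of $Y_i$ with the arc $e_b(t_0y+t_1y')$, $t\in S^1_+$. For $b\in V_i\cap V_j$, let $s_{ij}(y)=\pm1$ record the parity of the intersection of $X_{ij}$ with the point $e_b(y)$. As in Proposition \ref{cocycle}, these functions depend continuously on $b$ in $L^2$, and almost everywhere
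\begin{gather*}
f_b(y,y_1,y_2)=K_i(y,y_1)K_i(y,y_2)K_i(y_1,y_2),\\
K_j(y,y')=s_{ij}(y)K_i(y,y')s_{ij}(y'),\qquad s_{ij}s_{jl}s_{il}=(-1)^{x_{ijl}} .
\end{gather*}

Put $\mathcal H=L^2(H)$. Fix $b\in V_i$, and let $J(y)$ be the orthogonal projection of $\mathcal H$ onto the line through the unit vector $K_i(y,\,\cdot\,)$. Its integral kernel is $f_b(y,y_1,y_2)K_i(y_1,y_2)$. So by (\ref{noise}), in the Hilbert--Schmidt norm,
\[
\E\|J(y)-J(y\cos\theta+z\sin\theta)\|^2\le1/2 .
\]
Let $J=\sum_hJ_h$ be the Hermite expansion in $y$, and put $a_h=\E\|J_h\|^2$. Then $\sum a_h=1$ and $\sum(1-\cos^h\theta)a_h\le1/4$. Put $\ell=\lceil2/\theta^2\rceil$, so that $\cos^\ell\theta<1/2$. It follows that $\sum_{h>\ell}a_h\le1/2$, and hence $a_h\ge1/(2\ell+2)$ for some $h\le\ell$. Since $J(y)$ is a projection of rank one and $J_h(y)$ is self-adjoint,
\[
a_h=\E\tr(JJ_h)\le\E\|J_h\|_{\mathrm{op}}\le(\E\tr J_h^4)^{1/4}.
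\]

We estimate the last moment as in the noncommutative Khintchine inequality for Gaussian chaos \cite{HP}. Write $J_h=(h!)^{-1/2}I_h(M)$, where $M\in\mathcal H\otimes\mathcal H\otimes H^{\otimes h}$ is symmetric in each kind of slot and $\|M\|\le1$. For $0\le a\le h$, view $M$ as an operator
\[
M_{h,a}\co\mathcal H\otimes H^{\otimes a}\to\mathcal H\otimes H^{\otimes(h-a)} .
\]
By Wick's formula, $(h!)^2\,\E\tr J_h^4$ is a sum of at most $(4h-1)!!\le16^h(h!)^2$ contractions of four copies of $M$. In each of them the two $\mathcal H$-slots of the first copy are matched to different neighbours. Lemma \ref{network}, which holds equally for Hilbert spaces, bounds each contraction by $\max_a\|M_{h,a}\|_{\mathrm{op}}$. So for some $a\le h\le\ell$,
\[
\|M_{h,a}\|_{\mathrm{op}}\ge\lambda:=16^{-\ell}(2\ell+2)^{-4}.
\]

The squares of the singular values of $M_{h,a}$ sum to at most $1$. Hence the largest singular value has multiplicity $q\le\lambda^{-2}$, and $\sigma_q>\sigma_{q+1}$. Changing $i$ to $j$ conjugates $M_{h,a}$ by multiplication by $s_{ij}$. So the singular values are well defined continuous functions on $N$. The open sets $U_{h,a,q}=\{\sigma_q(M_{h,a})>\sigma_{q+1}(M_{h,a})\}$, for $a\le h\le\ell$ and $1\le q\le\lambda^{-2}$, therefore cover $N$. There are at most $L=(\ell+1)^2\lambda^{-2}$ of them, and $L\le e^{CD^2}$.

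Over $U_{h,a,q}\cap V_i$, the singular vectors belonging to $\sigma_1,\ldots,\sigma_q$ span a vector bundle $E_i$ of rank $q$. Multiplication by $s_{ij}$ gives isometries $E_i\to E_j$, whose composite around a triple intersection is $(-1)^{x_{ijl}}$. The frame bundles of the $E_i$, taken modulo $\pm1$, thus glue to a principal $PO(q)$-bundle with obstruction class $x$.
\end{proof}

For a class $x$ of degree two, put $\alpha_s(x)=\det(Q_aQ_bx)_{0\le a,b<2s}$. This class has degree less than $4^{s+1}$. Suppose that $x$ is a quadratic form in classes $t_u$ of degree one, and that its polar form has matrix $\beta$. Then
\begin{equation}\label{moore}
(Q_aQ_bx)=\mathsf T^{\mathsf t}\beta\,\mathsf T,\qquad\mathsf T=\big(t_u^{2^{a+1}}\big).
\end{equation}
So $\alpha_s(x)=0$ if $\beta$ has rank less than $2s$. For $x=\sum_{i=1}^st_{i1}t_{i2}$ in a polynomial ring, $\alpha_s(x)=(\det\mathsf T)^2$ is nonzero.

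\begin{lemma}\label{nilpotent}
If $2^s>q$, then $\alpha_s(w)^{q^4}=0$ in $H^*(BPO(q))$.
\end{lemma}

\begin{proof}
On an elementary abelian $2$-subgroup of $G=PO(q)$, the class $w$ restricts to a quadratic form whose polar form is the commutator pairing of the preimage in $O(q)$. If this had rank at least $2s$, there would be $s$ anticommuting pairs of matrices, with different pairs commuting. Over $\mathbb C$ they generate the algebra of $2^s\times2^s$ matrices, which is impossible for $q<2^s$. By (\ref{moore}), $\alpha_s(w)$ therefore vanishes on every such subgroup.

We finish with an argument of Quillen \cite{Qui}. The group $G$ acts faithfully and orthogonally on the space of $q\times q$ matrices, by conjugation. Let $F$ be the manifold of complete flags in that space. The map $H^*(BG)\to H^*_G(F)$ is injective, and all isotropy groups are elementary abelian $2$-groups. So $\alpha_s(w)$ vanishes on every orbit, and has positive filtration in the Leray spectral sequence of $EG\times_GF\to F/G$. Since $\dim F/G<q^4$, its $q^4$-th power is zero.
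\end{proof}

\begin{proof}[Proof of the lower bound]
Given $D\ge1$, take $L$ from Proposition \ref{projective}, and choose $s$ with $L<2^s\le2L$. If $\Theta(x)<D$, then $\alpha_s(x)^{L^4}$ vanishes on each of $L$ open sets covering $N$, by Lemma \ref{nilpotent}. Hence $\alpha_s(x)^{L^5}=0$. This class has degree less than $16L^7$. It is nonzero for $x=\sum_{i=1}^st_{i1}t_{i2}$ on any product of $2s$ real projective spaces, each of dimension at least $16L^7$. Thus $\Theta(n,2)\ge D$ whenever $n\ge32sL^7$. Since $\log L\le CD^2$, this gives $\Theta(n,2)\ge c_0\sqrt{\log n}$ for all large $n$.
\end{proof}

\end{document}
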